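\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\V}{\mathbb V}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\hP}{\hat{\mathbb P}}
\newcommand{\hE}{\hat{\mathbb E}}
\newcommand{\Pv}{\mathbf P}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\Lra}{\Longrightarrow}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\dep}{dep}

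\begin{document}

\title[Quenched stable limits on percolation clusters]{Quenched stable limits for the biased random walk on a supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A transient one-dimensional random walk in a random environment with strong traps has stable limit laws under the averaged measure, but has no limit law in a fixed environment. We study the same questions for the biased random walk on the infinite percolation cluster of $\Z^d$, for every $d\geq3$, every $p\in(p_c,1)$ and every bias. We find the exact tail asymptotics of the regeneration times. When the trapping exponent $\kappa$ is less than $2$ and the direction of the bias is irrational, we deduce $\kappa$-stable functional limit theorems for the hitting times and the position of the walk. These hold in almost every environment. In rational directions there are semistable limits along geometric sequences. We also prove, for $d\geq 3$, the conjecture of Fribergh and Hammond that the speed vanishes at the critical bias, and show that the displacement there is of exact order $n/\log n$.
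\end{abstract}

\maketitle

\section{Introduction and Notation}

A transient random walk in a random medium can be slowed down by rare regions that are easy to enter and hard to leave. For a random walk in an i.i.d.\ random environment on $\Z$ the strength of this effect is measured by an exponent $\kappa$. Kesten, Kozlov and Spitzer \cite{KKS} proved that the hitting times have a $\kappa$-stable limit under the averaged measure when $\kappa<2$. In a fixed environment there is no limit law \cite{PZ,Pet}. Instead the quenched law converges in distribution to a measure that is itself random \cite{PS13,DG,ESTZ}. Peterson and Samorodnitsky \cite{PS12} established this weak weak quenched limit for the whole paths of hitting times and of positions. The purpose of this paper is to find the limits of these two path processes in the standard multidimensional model of trapping, the biased random walk on a percolation cluster.

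Let $P$ be the law of Bernoulli bond percolation $\w$ on $\Z^d$ with parameter $p$, and let $\ell\in\R^d$ be the \emph{bias}. An open edge $\{x,y\}$ is given the conductance $c(x,y)=e^{(x+y)\cdot\ell}$, and a closed edge the conductance $0$. Under the \emph{quenched} law $P_\w$ the walk starts at $X_0=0$ and
\[
 P_\w(X_{n+1}=y\mid X_n=x)=\frac{c(x,y)}{\pi(x)},\qquad \pi(x)=\sum_y c(x,y).
\]
At an isolated vertex it stays put. Let $\Pv=P\times P_\w$ be the joint law of the environment and the walk, and let $\C_\infty$ be the infinite cluster. The \emph{averaged} law is $\P=\Pv(\,\cdot\mid 0\in\C_\infty)$, and ``almost every environment'' refers to $P(\,\cdot\mid0\in\C_\infty)$. There is only one standing assumption.

\begin{asm}\label{asm}
$d\geq3$, $p_c(d)<p<1$ and $\ell\neq0$.
\end{asm}

The mathematical study of this model began with Berger, Gantert and Peres \cite{BGP} and Sznitman \cite{Szn}, who showed that the speed is positive for a weak bias and zero for a strong one. The transition was located by Fribergh and Hammond.

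\begin{thm}[\cite{Szn,FH14}]\label{known}
$\P$-a.s., $X_n\cdot\ell\to\infty$ and $X_n/n$ converges to a constant $\mathrm v_P$. There is a $\lambda_c\in(0,\infty)$, depending only on $d$, $p$ and the direction of $\ell$, such that the following hold with $\kappa=\lambda_c/\|\ell\|_2$.
\begin{enumerate}
\item $\mathrm v_P\neq0$ if $\kappa>1$, and $\mathrm v_P=0$ if $\kappa<1$.
\item If $\kappa\leq1$, then $\log(X_n\cdot\ell)/\log n\to\kappa$, $\P$-a.s.
\item If $\kappa>2$, then the walk satisfies an averaged invariance principle.
\end{enumerate}
\end{thm}

For $\kappa\in(1,2)$ the polynomial order of the fluctuations was found by Bowditch and Croydon \cite{BC}. These results determine exponents but not limit laws. It has been conjectured that the walk has stable limits when the direction of $\ell$ is irrational, and that rational directions produce a logarithmic periodicity; see \cite[Section 1.6.1]{FH14}, \cite[Section 1.10]{Ham} and the survey \cite{BF}. Fribergh and Hammond also conjectured that $\mathrm v_P=0$ when $\kappa=1$ \cite[Remark 1.3]{FH14}.

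Statements of this kind have been proved in models with simpler traps. These include Galton--Watson trees \cite{BFGH,Ham}, a one-dimensional percolation model \cite{LM}, and heavy-tailed conductances, where a trap is a single edge (see \cite{FK}, and \cite{FLS,DS} for quenched versions). On the percolation cluster a trap that holds the walk for time $t$ has length of order $\log t$, and the walk has to travel alongside it after escaping.

\subsection{Main Results}
By the symmetries of the lattice we may suppose that $\ell_1=\max_i|\ell_i|$. Define the \emph{height} of $x\in\R^d$, the constant $\beta$ and the hitting times by
\[
 h(x)=x\cdot\ell/\ell_1,\qquad \beta=2\ell_1,\qquad T_a=\inf\{n\geq0:h(X_n)\geq a\}.
\]
Thus $h(e_1)=1$, and the height changes by at most $1$ along an edge. A time $n\geq1$ is \emph{fresh} if $X_n=X_{n-1}+e_1$ and $h(X_k)<h(X_{n-1})$ for all $k<n-1$. It is a \emph{regeneration time} if, in addition, $h(X_k)>h(X_n)$ for all $k>n$. Let $\tau=\tau_1<\tau_2<\cdots$ be the regeneration times, let $\tau_0=0$, and put
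\[
 \P'=\Pv(\,\cdot\mid\{-e_1,0\}\text{ is open}),\quad \D=\{h(X_n)>0\ \forall n\geq1\},\quad \hP=\P'(\,\cdot\mid\D).
\]
We check in Section \ref{regen} that, under $\P$, the blocks of the path between regeneration times are i.i.d., with the law of the first block under $\hP$, and that $\bar x=\hE X_\tau$ is finite.

Call $\ell$ \emph{rational} if it is a real multiple of a vector in $\Z^d$, and \emph{irrational} otherwise. Let $\G$ be the closure in $(0,\infty)$ of the group $\{e^{2x\cdot\ell}:x\in\Z^d\}$. Then $\G=(0,\infty)$ if $\ell$ is irrational, and $\G$ consists of the powers of a single number if $\ell$ is rational.

\begin{thm}\label{tail}
Let Assumption \ref{asm} hold. There is a non-zero measure $\Pi$ on $(0,\infty)$, with $\Pi(g\,\cdot)=g^{-\kappa}\Pi(\cdot)$ for all $g\in\G$, such that
\[
 t^\kappa\,\hP(\tau/t\in\cdot\,)\to\Pi\quad\text{vaguely on $(0,\infty]$, as $t\to\infty$ in $\G$.}
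\]
In particular, $t^\kappa\hP(\tau>t)$ is bounded away from $0$ and $\infty$ for $t\geq1$. If $\ell$ is irrational, then $\hP(\tau>t)\sim C_0t^{-\kappa}$ for some $C_0\in(0,\infty)$.
\end{thm}

For $\kappa\in(0,2)$ let $Z$ be the L\'evy process with
\[
 \log Ee^{i\theta Z(1)}=\int\bigl(e^{i\theta x}-1-i\theta\,q(x)\bigr)\,\Pi(dx),
\]
where $q(x)$ is $0$, $x\wedge1$ or $x$ according as $\kappa<1$, $\kappa=1$ or $\kappa>1$. In the same three cases let $m_\e$ be $0$, $\hE[\tau\wedge\e^{-1}]$ or $\hE\tau$. If $\ell$ is irrational, $Z$ is $\kappa$-stable and totally skewed to the right. If $\ell$ is rational, it is semistable. For $\kappa<1$ it is a strictly increasing subordinator, and $Z^{-1}$ denotes its continuous inverse. The rescaled paths of hitting times and of positions are
\[
 \T_\e(t)=\e^{1/\kappa}\bigl(T_{\fl{h(\bar x)t/\e}}-m_\e t/\e\bigr),\qquad
 \chi_\e(t)=\begin{cases}\e X_{\fl{t\e^{-1/\kappa}}}&\kappa\in(0,1),\\
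 m_\e\e^{1/\kappa}\bigl(X_{\fl{m_\e t/\e}}-\bar xt/\e\bigr)&\kappa\in[1,2).\end{cases}
\]

\begin{thm}\label{main}
Let Assumption \ref{asm} hold and let $\kappa\in(0,2)$. For almost every environment $\w$, as $\e\to0$ with $\e^{1/\kappa}\in\G$,
\[
 \T_\e\Lra Z\qquad\text{and}\qquad
 \chi_\e\Lra\begin{cases}Z^{-1}\,\bar x&\kappa\in(0,1),\\-Z\,\bar x&\kappa\in[1,2),\end{cases}
\]
in distribution under $P_\w$, in the Skorohod $M_1$-topology. Consequently the same limits hold under $\P$.
\end{thm}

\begin{rem}
For irrational $\ell$ there is no restriction on $\e$. In almost every environment, $X_n/n^\kappa$ then has a Mittag-Leffler limit if $\kappa<1$, and $(X_n-n\mathrm v_P)/n^{1/\kappa}$ has a stable limit if $\kappa\in(1,2)$. So the averaged picture is that of \cite{KKS}, while the randomness of the limiting quenched law found in \cite{PS12} disappears.
\end{rem}

The next corollary treats the two boundary values of $\kappa$, for rational and irrational directions alike, and the transversal fluctuations.

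\begin{cor}\label{cor}
Let Assumption \ref{asm} hold.
\begin{enumerate}
\item If $\kappa=1$, then $\mathrm v_P=0$. Moreover, there is an $A>0$ such that $\frac{\log n}{n}X_n\to\bar x/A$ in $P_\w$-probability, for almost every $\w$.
\item If $\kappa=2$, then $(X_{\fl{nt}}-nt\mathrm v_P)/\sqrt{n\log n}$ converges under $\P$ to $\sigma W(t)\mathrm v_P$, where $\sigma>0$ and $W$ is a standard one-dimensional Brownian motion.
\item If $\kappa<1$, let $\operatorname{pr}(x)=x-h(x)\bar x/h(\bar x)$. As $\e\to0$ with $\e^{1/\kappa}\in\G$, the process $\e^{1/2}\operatorname{pr}(X_{\fl{t\e^{-1/\kappa}}})$ converges under $\P$ to $W(Z^{-1}(t))$, where $W$ is a non-degenerate Brownian motion in $\ell^\perp$, independent of $Z$.
\end{enumerate}
\end{cor}

\begin{rem}
For rational $\ell$ the function $x^\kappa\Pi(x,\infty)$ is periodic in $\log x$. We do not prove that it is non-constant, so we do not show that passing to a subsequence is necessary. Our method also does not apply when $d=2$, where traps are not thin.
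\end{rem}

The main idea in the proof of Theorem \ref{tail} is to avoid describing the environment seen from a trap. Up to an error that is smaller by a power of $t$, a regeneration time of size $t$ is the number of entries into one dead end multiplied by the mean duration of a visit to it, and these two factors decouple. The tail of $\tau$ then inherits a renewal equation from the dead ends, which we solve as in Goldie's implicit renewal theory \cite{Gol}.

This requires a mass gap for long finite clusters. Their renewal structure was developed by Fribergh and Hammond \cite{FH24} and by Aoun and Khettabi \cite{AK}. A mass gap for all $p>p_c$ was recently proved by Fribergh and Hammond \cite{FH26}, as part of an ongoing study of this walk, and we claim no priority for it. We need a version for slabs together with a bound on double crossings, so we give an independent proof in Appendix \ref{app}. The passage to quenched limits uses two walks in one environment, following \cite{BS,BZ}; see also \cite{Sca}.

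Throughout, $c,C,\delta$ are positive constants that may change from line to line, $|x|$ is the supremum norm, $Q(x,r)=\{y\in\Z^d:|y-x|\leq r\}$, and $|A|$ is the number of vertices of $A$.

\section{Random Environment}\label{env}

For integers $a<b$ define the \emph{slab} $S[a,b)=\{x\in\Z^d:a\leq h(x)<b\}$, the \emph{layer} $L_a=S[a,a+1)$ and the half-space $H_a=S[a,\infty)$. A cluster of a set of vertices is a component of the open subgraph induced on that set. A \emph{crossing} of $S[a,b)$ is a \emph{finite} cluster of $S[a,b)$ that meets $L_a$ and $L_{b-1}$. A path cannot skip a layer, so a crossing of a slab contains a crossing of each of its sub-slabs.

An \emph{animal} is a finite connected subgraph $A$ of $\Z^d$. Its weight is
\[
 w(A)=(1-p)^{-2d}\,P(A\text{ is a cluster of }\Z^d).
\]
A vertex $z$ is a \emph{cut point} of $A$ if the vertices of $A$ with height in $[h(z)-1,h(z)+1]$ are exactly $z-e_1$, $z$ and $z+e_1$. A \emph{dead end} is an animal $D$ whose vertices of height at most $1$ are exactly $0$ and $e_1$. We write $h(D)$ for its maximal height, and call $D$ \emph{irreducible} if it has no cut point. A \emph{bridge} is a dead end $B$ with a vertex $b$ such that its vertices of height at least $h(b)-1$ are exactly $b-e_1$ and $b$.

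The concatenation $B\circ D=B\cup(b+D)$ of a bridge and a dead end is a dead end with cut point $b$. The only edges of $\Z^d$ that touch both parts are those at $b$. Counting these gives
\[
 w(B\circ D)=w(B)\,w(D).
\]
Cutting at the lowest cut point shows that every dead end that is not irreducible is uniquely of the form $B\circ D$ with $B$ an irreducible bridge. Let
\[
 I(\theta)=\sum_{B\text{ irreducible bridge}}w(B)e^{\theta h(B)},\qquad \zeta=\sup\{\theta:I(\theta)<1\}.
\]
The same sum over all bridges equals $\sum_{k\geq1}I(\theta)^k$. Clearly $\zeta<\infty$, and $I(\zeta)\leq1$ by monotone convergence. So $w(B)e^{\zeta h(B)}$ is the step law of a possibly defective renewal process with steps $h(B)\geq1$, and therefore
\begin{equation}\label{bridgeub}
 \sum_{B\text{ bridge},\ n\leq h(B)<n+1}w(B)\leq e^{-\zeta n}.
\end{equation}
From now on we \emph{define} $\kappa=\zeta/\beta$. Remark \ref{same} shows that this agrees with Theorem \ref{known}.

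For $x\in\C_\infty$ let $R(x)$ be the effective resistance from $x$ to infinity. A walk started at $x$ visits $x$ a geometric number of times, with mean $G(x)=\pi(x)R(x)$. By reversibility, it visits another vertex $y$ at most $\pi(y)R(x)$ times on average. See \cite[Chapter 2]{LP} for these facts and for the commute time identity.

The following estimates are proved in Appendix \ref{app}. The constants do not depend on $x$, $y$ or $a$.

\begin{prop}\label{perc}
We have $\zeta>0$. Moreover, with $\alpha=1/(3d)$ and some $\delta>0$, the following hold.
\begin{enumerate}
\item[(a)] If $\C_x$ is the cluster of $x$ in $\Z^d$ or in $H_a$, then $P(k\leq|\C_x|<\infty)\leq e^{-ck^\alpha}$.
\item[(b)] For $x\in H_a$, $P(x\conn\infty\text{ in }H_a,\ R(x)>ke^{-\beta a})\leq Ce^{-ck^\alpha}$.
\end{enumerate}
In the remaining parts $x,y\in L_0$, and clusters and crossings are those of $S[0,n)$.
\begin{enumerate}
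\item[(c)] $P(\C_x\text{ is a crossing})\leq e^{-\zeta n+o(n)}$.
\item[(d)] $P(\C_x\text{ and }\C_y\text{ are distinct crossings})\leq Ce^{-(\zeta+\delta)n}$.
\item[(e)] The probability that $\C_x$ is a crossing with no cut point of height in $[2n/5,3n/5]$ is at most $Ce^{-(\zeta+\delta)n}$.
\end{enumerate}
\end{prop}

A vertex $v$ is a \emph{door} if the edge $\{v-e_1,v\}$ is open and, once this edge is closed, the cluster of $v$ is $v+D$ for a dead end $D$. For given $v$ and $D$ this event has probability $p(1-p)^{2d-1}w(D)$. We write $D_v=v+D$ and call it the dead end of $v$. Two facts follow directly from the definitions.
\begin{itemize}
\item A cut point $v$ of $D_o$ is a door, and $D_v=D_o\cap\{h\geq h(v)\}$.
\item If $D_o$ and $D_{o'}$ intersect and $h(o)\leq h(o')$, then $D_{o'}\subset D_o$. Indeed, $D_{o'}$ is connected and does not contain $o-e_1$.
\end{itemize}
For a dead end $D$ put $\mu(D)=2e^{\beta/2}\sum_{\{x,y\}\in D}e^{(x+y)\cdot\ell}$, and write $\mu_v=\mu(D_v-v)$. Then
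\begin{equation}\label{mu}
 2e^{\beta h(D)}\leq\mu(D)\leq C|D|e^{\beta h(D)},\qquad \mu(B\circ D)=\mu(B)+e^{\beta h(B)}\mu(D).
\end{equation}
A \emph{sojourn} in $D_v$ lasts from a step into $v$ from $v-e_1$ until the next visit to $v-e_1$. Its duration $\xi$ satisfies
\begin{equation}\label{sojourn}
 E_\w\xi=\mu_v+1,\qquad E_\w\xi^2\leq C|D_v|\mu_v^2.
\end{equation}
The equality is the formula for the mean return time to $v-e_1$ in the network made of $D_v$ and the edge $\{v-e_1,v\}$. That edge has the smallest conductance in the network. By the commute time identity, the mean hitting time of $v-e_1$ from any vertex of $D_v$ is therefore at most $(\mu_v+2)|D_v|$. The inequality follows from this, the Markov property and $\xi^2\leq2\sum_{k<\xi}(\xi-k)$.

\begin{lem}\label{moments}
\begin{enumerate}
\item[(a)] The sum of $w(D)\mu(D)^\theta$ over all dead ends is finite if $0\leq\theta<\kappa$. The sum over irreducible dead ends is finite for some $\theta>\kappa$.
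\item[(b)] $I(\zeta)=1$. There is a $C_1$ such that, for all $r\geq0$, the bridges with height in $[r,r+C_1]$ have total weight at least $ce^{-\zeta r}$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the dead ends with $n-1\leq h(D)<n$. By Proposition \ref{perc}(a) and \eqref{mu}, those with more than $n^{2/\alpha}$ vertices make a contribution that is summable in $n$, for every $\theta$. The others have $\mu(D)\leq e^{\beta n+o(n)}$. If such a $D$ is a cluster of $\Z^d$, it is a crossing of $S[0,n)$. So (a) follows from parts (c) and (e) of the proposition.

By (a), $I$ is finite and continuous in a neighborhood of $\zeta$, which forces $I(\zeta)=1$. The renewal process above is thus proper with finite mean. Its overshoots are tight, and this gives (b).
\end{proof}

\section{Regeneration times}\label{regen}

Our regeneration times are a variant of those in \cite{SZ,Szn}. We derive their properties from transience and from the following result.

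\begin{thm}[{\cite[Theorem 1.10]{FH14}}]\label{box}
Let $f_1=\ell/\|\ell\|_2,f_2,\dots,f_d$ be an orthonormal basis and let $b>d+3$. For every integer $L\geq1$, with $\P$-probability at least $1-Ce^{-cL}$, the walk leaves the box $\{|z\cdot f_1|<L,\ |z\cdot f_i|<L^b\text{ for }i\geq2\}$ at a point with $z\cdot f_1\geq L$.
\end{thm}

Apply this to boxes of sizes $L,2L,3L,\dots$, each centered at the exit point of the previous one, and take a union bound over the polynomially many possible centers. If all the exits are forward, then $X\cdot f_1>Lj(j-3)/2$ while the walk is in the $j$th box. Hence, for some $b$ and all $r\geq2$,
\begin{equation}\label{confine}
 \P\bigl(h(X_n)>-r\text{ and }|X_n|\leq(r+h(X_n)^+)^b\text{ for all }n\bigr)\geq1-Ce^{-cr}.
\end{equation}

For real $a$, let $\F_a$ be generated by the states of the edges that have an endpoint of height less than $a$. Let $\mathcal G_a$ be generated by $\F_a$ and the path up to $T_a$. Under $\Pv$ the remaining edges are independent of $\mathcal G_a$.

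\begin{lem}\label{reg}
We have $\P'(\D)>0$, $\hP\leq C\P$ and
\begin{equation}\label{diam}
 \P\Bigl(\max_{n\leq\tau}|X_n|>r\Bigr)\leq Ce^{-r^c}.
\end{equation}
Let $\sigma$ be one of the $\tau_k$, $k\geq1$, or the first regeneration time after $T_a$. Given $\sigma<\infty$, the path $X_{\sigma+\cdot}-X_\sigma$ has law $\hP$ and is independent of the path up to $\sigma$. In the second case it is independent of this path and $\F_a$ jointly.
\end{lem}

\begin{proof}
By transience the minimal height of the path is attained for a last time. The Markov property and translation invariance then give $\Pv(\D)>0$. Opening $\{-e_1,0\}$ changes $P_\w(\D)$ by a bounded factor, since it only affects the first step. So $\P'(\D)>0$. As $\D$ implies $0\in\C_\infty$ almost surely, $\hP\leq C\P$.

Let $\gamma$ be a finite path that ends at $x$ at a fresh time, and let $\gamma'$ be a path from $x$ that afterwards stays strictly above $h(x)$. The only edge that touches both $\gamma\setminus\{x\}$ and $\gamma'$ is $\{x-e_1,x\}$, and this edge is open if the walk follows $\gamma$. Therefore
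\[
 \Pv(\gamma\text{ followed by }\gamma')=\Pv(\gamma)\,\P'(\gamma'-x).
\]
If $h(x)\geq a+1$, an event in $\F_a$ can be included with $\gamma$ on both sides. When $n$ is a regeneration time, the earlier regeneration times are determined by the path up to $n$, and the later ones are those of the shifted path. Summing over $\gamma$ proves the statements about $\sigma$.

For \eqref{diam}, let $r$ be a large integer and $a_j=3jr$. Say that trial $j$ succeeds if $T_{a_j}+1$ is fresh and the walk then stays strictly higher until $T_{a_{j+1}}<\infty$. An open edge in direction $e_1$ is taken with probability at least $1/(2d)$. So, given $\mathcal G_{a_j}$ and $T_{a_j}<\infty$, success has probability at least $p\P'(\D)/(2d)$. Except on an event of $\P$-probability $Ce^{-cr}$, one of the first $r$ trials succeeds. By \eqref{confine} and a union bound over starting points, we may also assume that the walk stays in $Q(0,r^{3b})$ until $T_{a_{r+1}}$, and never descends by $r$ from any point of this cube. The successful trial then yields a regeneration time before the walk leaves the cube.
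\end{proof}

Each regeneration block raises the height by at least $1$. Also, if $X_k=X_n$ with $k<n$, there is no regeneration time in $(k,n]$.

\section{Comparison with a single dead end}\label{compare}

In this section a \emph{test function} is a Lipschitz function $f:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$. For $t>0$ let
\[
 F(t)=\hE f(\tau/t),\qquad \Phi(t)=\sum_{D\text{ dead end}}w(D)f(\mu(D)/t).
\]
Theorem \ref{tail} rests on two statements. The first expresses $F$ as a mixture of dilations of $\Phi$. We will need almost no information about the mixing measure.

\begin{prop}\label{mixture}
\begin{enumerate}
\item[(a)] $\P(\tau>t)\leq t^{-\kappa+o(1)}$ as $t\to\infty$.
\item[(b)] There is a $\delta>0$, and for every large $t_0$ a finite measure $\nu=\nu_{t_0}$ on $[1,\sqrt{t_0}]$, such that for every test function $f$,
\[
 \sup_{t\geq t_0}\Bigl|F(t)-\int\Phi(t/y)\,\nu(dy)\Bigr|\leq C_f\,t_0^{-\kappa-\delta}.
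\]
\end{enumerate}
\end{prop}

The second is a rough lower bound.

\begin{lem}\label{lower}
$\hP(\tau>t)\geq t^{-\kappa-o(1)}$ as $t\to\infty$.
\end{lem}

We first deduce the theorem from these.

\begin{proof}[Proof of Theorem \ref{tail}]
All sums over $B$ are over irreducible bridges. Define
\[
 \mathcal LF(t)=F(t)-\sum_Bw(B)F(te^{-\beta h(B)}),
\]
and define $\mathcal L\Phi$ in the same way. Fix $\delta\in(0,\frac12\wedge\kappa)$ so small that Proposition \ref{mixture}(b) holds and the second sum in Lemma \ref{moments}(a) converges for $\theta=\kappa+\delta$. By Lemma \ref{moments}(a) and Proposition \ref{mixture}(a),
\begin{equation}\label{apriori}
 F(t)+\Phi(t)\leq C_\theta t^{-\theta}\qquad\text{for all }t>0,\ 0\leq\theta<\kappa.
\end{equation}

\textbf{Step 1: a renewal equation for $\Phi$.} By \eqref{mu}, $\mu(B\circ D)\leq2\mu(B)\mu(D)$ and
\begin{align*}
 \bigl|f(\mu(B\circ D)/t)-f(e^{\beta h(B)}\mu(D)/t)\bigr|
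 &\leq C\Bigl(\frac{\mu(B)}t\Bigr)^{2\delta}\Bigl(\frac{\mu(B\circ D)}t\Bigr)^{\kappa-\delta}\\
 &\leq Ct^{-\kappa-\delta}\mu(B)^{\kappa+\delta}\mu(D)^{\kappa-\delta},
\end{align*}
because the left side vanishes unless $\mu(B\circ D)>t$. Sum this with weights $w(B)w(D)$, and use $f(x)\leq x^{\kappa+\delta}$ for the irreducible dead ends. This gives $|\mathcal L\Phi(t)|\leq Ct^{-\kappa-\delta}$ for all $t>0$.

\textbf{Step 2: a renewal equation for $F$.} For the test function $f_0(x)=(x-1)^+\wedge1$, Lemma \ref{moments}(b) gives $\Phi(t)\geq ct^{-\kappa}$ when $t\geq1$. Using Proposition \ref{mixture} with $f_0$ at $t=t_0$, we obtain
\begin{equation}\label{numoment}
 \int y^\kappa\,\nu_{t_0}(dy)\leq t_0^{o(1)}.
\end{equation}
Now let $f$ be arbitrary and $t$ large. Take $t_0=t^{1-\eta}$, where $\eta>0$ satisfies $(1-\eta)(\kappa+\delta)>\kappa$. Proposition \ref{mixture}(b) applies to $F(t)$ and to all terms of $\mathcal LF(t)$ with $e^{\beta h(B)}\leq t^\eta$. Over the remaining $B$ the sum of $w(B)e^{\zeta h(B)}$ is at most $Ct^{-\eta\delta}$. By \eqref{apriori} and \eqref{numoment}, these $B$ contribute at most $t^{-\kappa-\eta\delta+o(1)}$ both to $\mathcal LF(t)$ and to $\int\mathcal L\Phi(t/y)\,\nu(dy)$. Finally, by Step 1 and since $y\leq\sqrt t$,
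\[
 \int|\mathcal L\Phi(t/y)|\,\nu(dy)\leq Ct^{-\kappa-\delta}\int y^{\kappa+\delta}\,\nu(dy)\leq t^{-\kappa-\delta/2+o(1)}.
\]
Thus $\mathcal LF(t)=O(t^{-\kappa-\delta'})$ for some $\delta'\in(0,\kappa)$.

\textbf{Step 3: convergence.} Let $Y$ equal $\beta h(B)$, where $B$ has law $w(B)e^{\zeta h(B)}$. Put $g(x)=e^{\kappa x}F(e^x)$ and $\psi(x)=e^{\kappa x}\mathcal LF(e^x)$. Then
\begin{equation}\label{renewal}
 g(x)=\psi(x)+Eg(x-Y),\qquad x\in\R.
\end{equation}
The function $\psi$ is continuous and $|\psi(x)|\leq Ce^{-\delta'|x|}$, so it is directly Riemann integrable. Since $g(x)\leq e^{\kappa x}$ and $Y\geq\beta$, iterating \eqref{renewal} shows that $g$ is the convolution of $\psi$ with the renewal measure of $Y$.

The single edge $\{0,e_1\}$ is a bridge, and so is the path with steps $e_1,e_1,e_1,e_i,e_1,e_1,e_1$. Hence the closed group generated by the support of $Y$ is the closure of $\beta h(\Z^d)$, which is $\log\G$. By the key renewal theorem \cite[Chapter XI]{Fel}, $t^\kappa F(t)$ has a finite limit as $t\to\infty$ in $\G$. Dilations of test functions by elements of $\G$ span all bounded Lipschitz functions that vanish near $0$. This gives vague convergence to a measure $\Pi$ with the stated scaling property, and the scaling excludes an atom at $\infty$.

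\textbf{Step 4: $\Pi\neq0$.} Take $f=f_0$. Integrating \eqref{renewal} gives
\[
 \int_{-\infty}^x\psi(y)\,dy=\int_0^\infty g(x-y)P(Y>y)\,dy.
\]
If $\Pi=0$, then $g(x)\to0$ as $x\to\infty$ through all real values, because $F$ is monotone. Then $\int_\R\psi=0$, and so both sides above are $O(e^{-\delta'x})$. Since $P(Y>y)=1$ for $y<\beta$, it follows that $F(t)=O(t^{-\kappa-\delta'})$. This contradicts Lemma \ref{lower}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
Let $r$ be large. By Lemma \ref{moments}(b) and Proposition \ref{perc}(a), the bridges with height in $[r,r+C_1]$ and at most $r^{2/\alpha}$ vertices have total weight at least $ce^{-\zeta r}$. Condition on $\mathcal G_{2jr}$, with $T_{2jr}<\infty$, and let $v=X_{T_{2jr}}+e_1$. With probability at least $ce^{-\zeta r}$, $v$ is a door and $D_v-v$ is such a bridge. The walk then steps to $v$ with probability at least $1/(2d)$. By \eqref{mu}, \eqref{sojourn} and the Paley--Zygmund inequality, the sojourn lasts longer than $e^{\beta r}$ with probability at least $cr^{-2/\alpha}$. It ends before $T_{2(j+1)r}$.

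Let $n=\lceil r^{1+2/\alpha}e^{\zeta r}\rceil$. With $\hP$-probability tending to $1$, such a sojourn occurs for some $j<n$. It lies within a single regeneration block, which is one of the first $2nr+1$. Hence $(2nr+1)\hP(\tau>e^{\beta r})\geq1/2$.
\end{proof}

\section{The time spent in a deep trap}\label{trap}

In this section we prove Proposition \ref{mixture}. Let $m\geq3$ be an integer, and let
\[
 s=3\Bigl\lfloor\frac{\log t_0}{3\beta m}\Bigr\rfloor,\qquad u=e^{\beta s},\qquad\text{so that}\quad ct_0\leq u^m\leq t_0.
\]
Any fixed power of $s$ is $u^{o(1)}$. An event is \emph{negligible} if its $\Pv$-probability is smaller than every power of $u^{-1}$ as $t_0\to\infty$.

Choose $b_1>2/\alpha$ large and then $b_2>b_1$ large, and put $\Lambda_1=Q(0,s^{b_1})$, $\Lambda_2=Q(0,s^{b_2})$ and $\Lambda_3=Q(0,2s^{b_2})$. By Proposition \ref{perc}(a),(b) and union bounds, the following hold outside a negligible event, for all $z\in\Lambda_2$ and all integers $a\in[h(z)-s^2,h(z)]$.
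\begin{enumerate}
\item[(E1)] Every dead end $D_v$ that contains $z$ has at most $s^{2/\alpha}$ vertices. So does the cluster of $z$ in $H_a$, if it is finite.
\item[(E2)] If $z\conn\infty$ in $H_a$, then $R(z)\leq s^{2/\alpha}e^{-\beta a}$.
\end{enumerate}
Let $\mathcal W$ be the event that either $0\notin\C_\infty$ or the following both hold.
\begin{enumerate}
\item[(W1)] The walk stays in $\Lambda_1$ until time $\tau$, and every visited vertex of height at most $ds^{b_1}+1$ lies in $\Lambda_2$.
\item[(W2)] Each $z\in\Lambda_2\cap\C_\infty$ is visited at most $s^2G(z)$ times.
\end{enumerate}
The complement of $\mathcal W$ is negligible, by \eqref{confine}, \eqref{diam} and the geometric law of the number of visits.

\subsection{Occupied slabs}
Let $S_j=S[js,(j+1)s)$ and $j(z)=\fl{h(z)/s}$. A crossing of a slab is \emph{visible} if it contains a path in $\Lambda_3$ joining the two extreme layers. Call $S_j$ \emph{occupied} if it has a visible crossing. An occupied slab $S_j$ is \emph{regular} if
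\begin{itemize}
\item its lower third and its upper third each have only one visible crossing, and
\item every visible crossing of $S_j$ has a cut point with height in the middle fifth of $[js,(j+1)s]$.
\end{itemize}
Otherwise it is \emph{defective}. A regular slab has a unique visible crossing $\Gamma_j$, and we fix such a cut point $x_j$ of $\Gamma_j$.

The states of different slabs are independent, and only $u^{o(1)}$ slabs meet $\Lambda_3$. By Proposition \ref{perc}(c), a slab is occupied with probability at most $u^{-\kappa+o(1)}$. By parts (c), (d) and (e), it is defective with probability at most $u^{-\kappa(1+\delta_1)+o(1)}$, where $\delta_1>0$ does not depend on $m$. Here (d) is applied to one third of the slab and (c) to the other two thirds. Let $n_{\rm occ}$ and $n_{\rm def}$ count the occupied and the defective slabs. For fixed $k\geq k'\geq0$ we get
\begin{equation}\label{count}
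 P(n_{\rm occ}\geq k,\ n_{\rm def}\geq k')\leq u^{-\kappa(k+\delta_1k')+o(1)}.
\end{equation}

Say that $A\subset\Lambda_3$ \emph{spans} $S_j$ if it meets both extreme layers of $S_j$ and is either a finite cluster of some $H_a$ with $a\leq js$, or a dead end $D_o$ with $h(o)<js$. Every cluster of $S_j$ that meets $A$ is then contained in $A$, so $S_j$ is occupied.

\begin{lem}\label{span}
If $A$ spans a regular slab $S_j$, then $\Gamma_j\subset A$ and $x_j$ is a cut point of $A$. Moreover, $x_j$ is a door and $D_{x_j}=A\cap\{h\geq h(x_j)\}$.
\end{lem}

\begin{proof}
$A$ contains a visible crossing of $S_j$, which must be $\Gamma_j$. A vertex of $A$ in the middle third of $S_j$ is joined within $A\cap S_j$ to an extreme layer. The joining path meets a visible crossing of the lower or the upper third, and by uniqueness that crossing is contained in $\Gamma_j$. So $A$ and $\Gamma_j$ have the same vertices in the middle third. The remaining claims follow from this.
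\end{proof}

For $z\in\Lambda_2\cap\C_\infty$ define the \emph{depth}
\[
 \dep(z)=\inf\{r\in\Z_+:z\conn\infty\text{ in }H_{(j(z)-r)s}\},
\]
and call $z$ \emph{deep} if $\dep(z)\geq m-1$. Assume (E1) and (E2). If $r<\dep(z)$ and $r\leq m+1$, the cluster of $z$ in $H_{(j(z)-r)s}$ is finite. It meets the lowest layer of this half-space because $z\in\C_\infty$, so it spans the $r$ slabs below $S_{j(z)}$. Thus a deep vertex forces $n_{\rm occ}\geq m-2$. If $n_{\rm occ}\leq m$, then
\begin{equation}\label{green}
 \dep(z)\leq m+1\qquad\text{and}\qquad G(z)\leq u^{\dep(z)+1+o(1)},
\end{equation}
where the second bound uses (E2) and $\pi(z)\leq Cu^{j(z)+1}$.

\begin{proof}[Proof of Proposition \ref{mixture}(a)]
Suppose that $0\in\C_\infty$, that $n_{\rm occ}\leq m$, and that (E1), (E2) and $\mathcal W$ hold. If $\tau>u^m$, then some $z\in\Lambda_1$ visited before $\tau$ has $G(z)\geq u^{m-o(1)}$. By \eqref{green} this vertex is deep. Hence \eqref{count} gives $\P(\tau>t_0)\leq u^{-\kappa(m-2)+o(1)}$. Since $m$ is arbitrary, the claim follows.
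\end{proof}

\subsection{The marked door}
We now fix the constants
\[
 k_0=\lceil3/\delta_1\rceil,\quad k_1=k_0+\lceil4\kappa\rceil+6,\quad k_2=k_1+3k_0+4,\quad m=2k_2+2.
\]
An environment is \emph{good} if (E1) and (E2) hold, $n_{\rm occ}\leq m$, and either $n_{\rm occ}<m-2$ or $n_{\rm def}<k_0$. By \eqref{count},
\begin{equation}\label{goodprob}
\begin{gathered}
 P(\text{not good})\leq u^{-\kappa(m+1)+o(1)},\\
 P(\text{good, with a deep vertex})\leq u^{-\kappa(m-2)+o(1)}.
\end{gathered}
\end{equation}

A door $v$ is \emph{marked}, with \emph{origin} $o$, if $o$ is a door, $v$ is the lowest cut point of $D_o$ with $h(v)\geq h(o)+k_1s$, and $v$ is not a cut point of any $D_{o'}$ with $h(o')<h(o)$.

\begin{lem}\label{geometry}
In a good environment with a deep vertex, exactly one marked door $v$ has a deep vertex in its dead end. Every $z\in\Lambda_2\cap\C_\infty$ outside $D_v$ has $\dep(z)<k_2$, and $\mu_v\leq u^{m+2-k_1+o(1)}$.
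\end{lem}

\begin{proof}
Let $z$ be deep and put $i=j(z)-\dep(z)+1$. The cluster of $z$ in $H_{is}$ spans $S_j$ for all $j\in J=[i,j(z)-1]$, and $|J|\geq m-2$. So at most two occupied slabs have indices outside $J$, and among any $k_0$ occupied slabs there is a regular one.

By Lemma \ref{span}, $z\in D_{x_j}$ for every regular $j\in J$. By (E1) only finitely many dead ends contain $z$. Let $o$ be the lowest of their doors, so that $j(o)<i+k_0$. The dead end $D_o$ spans $S_j$ for $j(o)<j<j(z)$. By Lemma \ref{span} it has a lowest cut point $v$ with $h(v)\geq h(o)+k_1s$, and
\[
 j(v)\leq j(o)+k_1+k_0<i+k_1+2k_0<j(z).
\]
Hence $z\in D_v$. Any dead end with cut point $v$ contains $z$, so $v$ is marked with origin $o$.

Let $v'$ be any marked door with $z\in D_{v'}$, and let $o'$ be its origin. Then $D_{o'}\subset D_o$. Both dead ends span the slabs with $j(o')<j<j(v')$. There are at least $k_1-1\geq k_0$ of these, so one of them, $S_j$, is regular. By Lemma \ref{span}, $D_{o'}$ and $D_o$ agree on $\{h\geq h(x_j)\}$. Therefore $v'$ is a cut point of $D_o$. The definition of a marked door now gives $o'=o$ and $v'=v$.

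Next let $\dep(z')\geq k_2$. The cluster of $z'$ in a suitable half-space spans at least $k_2-1$ slabs below $z'$. Among their indices, at most two are outside $J$, at most $k_1+2k_0$ lie in $J$ and do not exceed $j(v)$, and fewer than $k_0$ belong to defective slabs. So this cluster spans a regular $S_j$ with $j\in J$ and $j>j(v)$. By Lemma \ref{span}, $z'\in D_{x_j}\subset D_v$. In particular $D_v$ contains all deep vertices. The previous paragraph applies to each of them, which proves uniqueness.

Finally, $D_o$ spans at most $m$ slabs, so $h(D_v-v)\leq(m+2-k_1)s$. The bound on $\mu_v$ follows from \eqref{mu} and (E1).
\end{proof}

\subsection{Decoupling at the door}
For a door $v$ with $h(v)>0$, let $\sigma_v$ be the first time at which the walk visits $\{h\geq h(v)\}\setminus D_v$. The \emph{reduced path} is the path up to $\sigma_v$, with each sojourn in $D_v$ replaced by a single visit to $v$. Let $N_v$ be the number of these visits. Let $Y_v$ be the indicator of the event that
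\begin{enumerate}
\item $v$ is a marked door and $0\conn\infty$ in $\{h<h(v)\}$;
\item $\sigma_v<\infty$ and $1\leq N_v\leq u^{m/2}$;
\item the reduced path has positive height after time $0$;
\item there is no fresh time before the first visit to $v$ after which the reduced path stays strictly higher.
\end{enumerate}
Our approximation to $f(\tau/t)\mathbf 1_\D$ is
\[
 \Sigma=\sum_{v\in\Lambda_1,\ h(v)>0}Y_v\,f(N_v\mu_v/t).
\]

\begin{lem}\label{factor}
There is a finite measure $\nu$ on $[1,u^{m/2}]$, not depending on $f$ or $t$, such that $\E'\Sigma=\P'(\D)\int\Phi(t/y)\,\nu(dy)$.
\end{lem}

\begin{proof}
Condition on the event that $v$ is a door with $D_v=v+D$. Among the edges generating $\F_{h(v)}$, this event constrains only those at $v$, and it does so in the same way for all $D$. Given these edges, the reduced path is a Markov chain that moves like $X$ on $\{h<h(v)\}$, steps from $v$ to $v-e_1$, and stops on reaching $\{h\geq h(v)\}\setminus\{v\}$. So the joint law of these edges and the reduced path does not depend on $D$.

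Given that $v$ is a door, a vertex $o$ is a door having $v$ as a cut point of $D_o$ exactly when the following holds. Some translated bridge $o+B$ ends at $v$, its edges and $\{o-e_1,o\}$ are open, and all other edges touching $(o+B)\setminus\{v\}$ are closed. This event belongs to $\F_{h(v)}$, and the cut points of $D_o$ below $v$ are those of $o+B$. Thus being marked is determined by $\F_{h(v)}$, and the conditional law $P^{(v)}$ of $(Y_v,N_v)$ does not depend on $D$. The lemma holds with
\[
 \nu=\frac{p(1-p)^{2d-1}}{\P'(\D)}\sum_vP^{(v)}(Y_v=1,\ N_v\in\cdot\,).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{mixture}(b)]
Let $t\geq u^m$. By Lemma \ref{factor}, it suffices to show that
\[
 \E'\bigl|f(\tau/t)\mathbf 1_\D-\Sigma\bigr|\leq u^{-\kappa m-(1\wedge\kappa)+o(1)}.
\]
Since $\Sigma\leq|\Lambda_1|$, by \eqref{goodprob} we may restrict to good environments and to $\mathcal W$.

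If $v'\in\Lambda_1\cap\C_\infty$ is a door and $z$ is a highest vertex of $D_{v'}$, then $R(z)\geq R(v'-e_1)$. So \eqref{mu} and (E1) give
\begin{equation}\label{top}
 G(v'-e_1)\,\mu_{v'}\leq u^{o(1)}G(z).
\end{equation}
By (W2), \eqref{top} and \eqref{green}, the term of $\Sigma$ indexed by $v'$ vanishes unless $D_{v'}$ contains a deep vertex. As in the proof of part (a), $f(\tau/t)\mathbf 1_\D$ vanishes unless a deep vertex is visited before $\tau$. We may therefore assume that $0\in\C_\infty$ and that there is a deep vertex. Let $v$ be the door of Lemma \ref{geometry} and $o$ its origin. Only $v$ can contribute to $\Sigma$. If either of our two quantities is non-zero, then $v\in\Lambda_1$, and the walk visits $v$ and later $o-e_1$ while staying at positive height. So we may also assume that $v\in\Lambda_1$ and $h(o)>1$. By \eqref{goodprob}, it remains to prove that in every such environment
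\begin{equation}\label{goal}
 E_\w\bigl[\,|f(\tau/t)\mathbf 1_\D-Y_vf(N_v\mu_v/t)|\,;\mathcal W\bigr]\leq u^{-2\kappa-1+o(1)}.
\end{equation}

\textbf{Step 1: the walk does not come back.} The time $\sigma_v$ is finite by transience. Let $y=X_{\sigma_v}$, and note that $y\notin D_o$. There is a regular slab $S_j$ with $j(o)<j(v)-k_0\leq j<j(v)$, and $\Gamma_j\subset D_o$. Suppose that the reduced path lies in $\Lambda_2$, as it does on $\mathcal W$. Consider the walk from its last visit to $L_{js}$ before $\sigma_v$ until $\sigma_v$. This piece stays in $H_{js}$. It avoids $D_o$, which can only be left through $o-e_1$. So it contains a path joining the extreme layers of $S_j$ whose cluster in $S_j$ is not $\Gamma_j$. That cluster must be infinite. Consequently
\[
 0\conn\infty\text{ in }\{h<h(v)\}\qquad\text{and}\qquad y\conn\infty\text{ in }H_{js}.
\]
By (E2), $R(y)\leq u^{-j+o(1)}$. The probability that a walk started at $y$ ever visits $\Lambda_2\cap\{h\leq h(o)\}$ is therefore at most
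\[
 \sum_{x\in\Lambda_2,\ h(x)\leq h(o)}\pi(x)R(y)\leq u^{j(o)+1-j+o(1)}\leq u^{k_0+1-k_1+o(1)}.
\]
This is smaller than the right side of \eqref{goal}. In view of (W1), we may assume from now on that the walk stays strictly above $h(o)$ after $\sigma_v$. Then $N_v$ counts all sojourns in $D_v$.

\textbf{Step 2: the meaning of $Y_v$.} We claim that $Y_v=1$ if and only if $\D$ occurs and $v$ is visited before $\tau$. Condition (1) holds by Step 1. By (W2), \eqref{green} and Lemma \ref{geometry}, $N_v\leq u^{k_2+o(1)}\leq u^{m/2}$. So condition (2) says that $v$ is visited.

The parts of the walk omitted from the reduced path lie above $h(o)$. Hence condition (3) is equivalent to $\D$. The reduced path returns to $o-e_1$ after visiting $v$. So a fresh time that violates condition (4) has height below $h(o)$, and is a true regeneration time. Conversely, a regeneration time before the first visit to $v$ violates (4). Since the first visit to $v$ is not itself a regeneration time, the claim follows.

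If $Y_v=0$, both terms in \eqref{goal} vanish, because all deep vertices lie in $D_v$. If $Y_v=1$, all sojourns in $D_v$ take place between two visits to $v-e_1$, and hence before $\tau$.

\textbf{Step 3: the sojourns.} Let $\xi_1,\xi_2,\dots$ be the durations of the successive sojourns in $D_v$, extended to an infinite i.i.d.\ sequence. By $\mathcal W$, \eqref{green} and Lemma \ref{geometry}, the time spent outside $D_v$ before $\tau$ is at most $u^{k_2+o(1)}$. Put $N^*=s^2G(v-e_1)$. When $Y_v=1$ we get
\[
 |\tau-N_v\mu_v|\leq u^{k_2+o(1)}+\max_{k\leq N^*}\Bigl|\sum_{i\leq k}(\xi_i-E_\w\xi_i)\Bigr|.
\]
By \eqref{top} and \eqref{green}, $N^*\mu_v\leq u^{m+2+o(1)}$. Doob's inequality, \eqref{sojourn} and Lemma \ref{geometry} bound the mean of the maximum by
\[
 C\bigl(N^*|D_v|\mu_v^2\bigr)^{1/2}\leq u^{m+2-k_1/2+o(1)}.
\]
Now $f$ is Lipschitz and $t\geq u^m$, while $2-k_1/2$ and $k_2-m$ are both at most $-2\kappa-1$. This proves \eqref{goal}.
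\end{proof}

\section{Quenched limits for the regeneration times}\label{quenched}

Let $\kappa\in(0,2)$, and let $\e\to0$ with $\e^{1/\kappa}\in\G$. Define
\[
 \U_\e(t)=\e^{1/\kappa}\bigl(\tau_{\fl{t/\e}}-m_\e t/\e\bigr).
\]
Theorem \ref{tail}, Lemma \ref{reg} and the classical limit theorem for triangular arrays \cite[Chapters 15, 16]{Kal} show that $\U_\e\Lra Z$ under $\P$ in the $J_1$-topology. The goal of this section is the quenched version.

\begin{prop}\label{Uquenched}
For almost every $\w$, $\U_\e\Lra Z$ under $P_\w$ in the $J_1$-topology.
\end{prop}

Let $X$ and $X'$ be independent walks in the same environment, with joint law still denoted by $\Pv$. From now on $\mathcal G_a$ is generated by $\F_a$ and both paths up to their hitting times $T_a$ and $T_a'$. The following lemma says that the walks are seldom close. Its proof adapts the intersection estimates of \cite{BZ}.

\begin{lem}\label{encounter}
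For $n,\rho\geq1$, the expected number of integers $a\in[1,n]$ such that $T_a,T'_a<\infty$ and $|X_{T_a}-X'_{T'_a}|\leq\rho$ is at most $C\rho^2n^{3/4}$.
\end{lem}

\begin{proof}
Let $\varphi(x)=x_2-h(x)\bar x_2/h(\bar x)$. Under $\hP$ the variable $\varphi(X_\tau)$ has mean zero and finite variance. The variance is positive. Indeed, each of $e_1$ and $6e_1+e_2$ is a regeneration point with positive probability, and $\varphi(e_2)-h(e_2)\varphi(e_1)=1$. Put $g_a=|\varphi(X_{T_a})-\varphi(X'_{T'_a})|$.

We claim that there are integers $A\geq2$ and $r_0$ with the following property. For integers $r\geq r_0$, on the event $\{g_a\geq r\}$,
\begin{equation}\label{scale}
 \Pv\bigl(g_{a+k}\geq r/2\text{ for }k=1,\dots,A^2r^2,\ \ g_{a+A^2r^2}\geq Ar\bigm|\mathcal G_a\bigr)\geq A^{-3/2}.
\end{equation}
Suppose that $\varphi(X_{T_a})>\varphi(X'_{T'_a})$. Ask both walks to take one step in direction $e_1$, and then to follow paths $\gamma,\gamma'$ that stay strictly higher than their starting points and stop on reaching height $a+A^2r^2$. Require that $\varphi(z)-\varphi(z')\geq r/2$ whenever $z\in\gamma$, $z'\in\gamma'$ and $|h(z)-h(z')|\leq1$, and that this difference is at least $Ar$ at the endpoints.

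For large $r$ no edge touches both $\gamma$ and $\gamma'$. So the conditional probability of these requirements is at least $(p\P'(\D)/2d)^2$ times their probability for two \emph{independent} walks with law $\hP$. Apply Donsker's theorem and the law of large numbers to the regeneration blocks, and use \eqref{diam} to control the path within blocks. As $r\to\infty$, the lower limit of the latter probability is at least the probability that a Brownian motion of fixed variance, started at $1$, stays above $1/2$ on $[0,A^2]$ and ends above $A$. By the reflection principle this is at least $c/A$, with $c$ independent of $A$. Taking $A$ and then $r_0$ large gives \eqref{scale}.

There is also an $a_0$ such that $\Pv(g_{a+a_0}\geq r_0\mid\mathcal G_a)\geq c$ for all positions of the walks at $T_a$ and $T'_a$. To see this, prescribe two suitable paths of bounded length in $H_a$, using steps $e_1$ and $\pm e_2$, and open their edges.

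Start with this estimate and then apply \eqref{scale} with $r=r_0,Ar_0,A^2r_0,\dots$ until height $a+n$ is passed. With conditional probability at least $cn^{-3/4}$ we have $g_{a+k}\geq c\sqrt k$ for all $a_0\leq k\leq n$. Call $a$ an encounter if it is counted in the lemma. We have shown that, given an encounter at $a$, there is no encounter in $[a+C\rho^2,n]$ with probability at least $cn^{-3/4}$. At most $C\rho^2+1$ encounters can have this property, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Uquenched}]
Write $n=1/\e$, fix an integer $t_*$, and let $d^{J_1}$ be the Skorohod metric on $D[0,t_*]$. Put $L=\lceil n^{1/50}\rceil$ and $\eta=1/200$. A regeneration block is \emph{long} if its duration exceeds $n^{(1-\eta)/\kappa}$. By Theorem \ref{tail} this has $\hP$-probability at most $Cn^{\eta-1}$.

\textbf{Step 1: localizing the long blocks.} For $1\leq i\leq i_*=\fl{t_*nh(\bar x)/L}$, let $\sigma_i$ be the first regeneration time after $T_{iL}$. Let $\Theta_i$ be the total duration of the long blocks that follow $\sigma_i$ and end at height at most $h(X_{\sigma_i})+L-2\sqrt L$. By Lemma \ref{reg}, given $\sigma_i<\infty$, the variable $\Theta_i$ is independent of $\mathcal G_{iL}$. Its law $\lambda$ does not depend on $i$, and
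\begin{equation}\label{nonzero}
 \lambda(0,\infty)\leq CLn^{\eta-1}.
\end{equation}
Define $\tilde\Theta_i$ in the same way from the path on $[T_{iL},T_{(i+1)L}]$ alone, treating a fresh time as a regeneration time if the path stays strictly higher until $T_{(i+1)L}$. Set $\tilde\Theta_i=0$ if this path leaves $Q(X_{T_{iL}},L^2)$ or if $T_{(i+1)L}=\infty$.

By \eqref{diam}, outside an event of $\P$-probability smaller than any power of $1/n$, the first $Cn$ blocks have diameter at most $L^{1/3}$. In that case $h(X_{\sigma_i})\leq iL+\sqrt L$, the two notions of regeneration agree up to height $(i+1)L-\sqrt L$, and the path does not leave the cube. Hence $\tilde\Theta_i=\Theta_i$ for all $i\leq i_*$.

\textbf{Step 2: approximating $\U_\e$.} Let $c_n=n^{1-1/\kappa}(m_\e-\hE[\tau;\tau\leq n^{(1-\eta)/\kappa}])$. Theorem \ref{tail} gives $|c_n|\leq Cn^\eta$. Define
\[
 \V_\e(t)=n^{-1/\kappa}\sum_{1\leq i\leq tnh(\bar x)/L}\tilde\Theta_i-c_nt.
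\]
We claim that
\begin{equation}\label{UV}
 \P\bigl(d^{J_1}(\U_\e,\V_\e)>n^{-c}\bigr)\leq Cn^{-c}.
\end{equation}
Let $\V^\circ_\e$ be defined like $\V_\e$, with the sum replaced by the total duration of the long blocks with indices in $[2,tn]$. Apart from rounding and the first block, which is controlled by Proposition \ref{mixture}(a), $\U_\e-\V_\e^\circ$ is a sum of i.i.d.\ centered variables. Its variance at time $t_*$ is at most $Cn^{-\eta(2/\kappa-1)}$. By Kolmogorov's inequality, \eqref{UV} holds with $\V_\e^\circ$ in place of $\V_\e$.

Outside an event of probability $Cn^{-c}$, the blocks with indices $2\leq k\leq2t_*n$ have the following properties.
\begin{itemize}
\item $|h(X_{\tau_k})-kh(\bar x)|\leq n^{2/3}$ for all such $k$.
\item The indices of the long blocks are at least $n^{3/4}$ away from each other, from $0$ and from $t_*n$.
\item No long block starts at a height within $3\sqrt L$ of $L\Z$.
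\end{itemize}
The first follows from Kolmogorov's inequality. The second fails with probability at most $Cn^{2\eta-1/4}$. For the third, a block is independent of its starting height, and at most $Cn/\sqrt L$ blocks start at such heights below $Cn$. This gives the bound $Cn^\eta/\sqrt L$.

When these properties and the conclusion of Step 1 hold, $\V_\e$ and $\V_\e^\circ$ have the same jumps on $[0,t_*]$, in the same order, at times that differ by at most $Cn^{-1/3}$. Then $d^{J_1}(\V_\e,\V_\e^\circ)\leq Cn^{\eta-1/3}$, and \eqref{UV} follows.

\textbf{Step 3: two walks.} In this step we condition on $\{0\conn H_L\}\in\F_L$ in place of $\{0\in\C_\infty\}$. By Proposition \ref{perc}(a), this changes probabilities by less than any power of $1/n$. By Step 1, the conditional laws of $\tilde\Theta_i$ and of $\tilde\Theta_i'$ given $\mathcal G_{iL}$ equal $\lambda$, up to an expected total variation error that is also smaller than any power of $1/n$.

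If $|X_{T_{iL}}-X'_{T'_{iL}}|>3L^2$, the two variables use disjoint sets of unrevealed edges, so they are conditionally independent. Otherwise we use the fact that any coupling of $\lambda$ with itself is within $4\lambda(0,\infty)$ of $\lambda\otimes\lambda$ in total variation. The pair $(\tilde\Theta_i,\tilde\Theta'_i)$ is $\mathcal G_{(i+1)L}$-measurable, so these errors can be added over $i$. By \eqref{nonzero} and Lemma \ref{encounter}, the total variation distance between the law of $(\tilde\Theta_i,\tilde\Theta'_i)_{i\leq i_*}$ and $\lambda^{\otimes2i_*}$ is at most
\[
 CLn^{\eta-1}\cdot L^4n^{3/4}+Cn^{-1}\leq Cn^{-1/10}.
\]

\textbf{Step 4: conclusion.} Let $\Psi$ be a bounded Lipschitz function on $D[0,t_*]$. By Step 3 the variance of $E_\w\Psi(\V_\e)$ is at most $Cn^{-1/10}$. Together with \eqref{UV} this gives
\[
 \E\bigl|E_\w\Psi(\U_\e)-\E\Psi(\U_\e)\bigr|\leq C\e^c,
\]
where $c$ does not depend on $\Psi$ or $t_*$. We apply the Borel--Cantelli lemma to a countable convergence determining family of such functions, for each $t_*$. This proves the proposition along any fixed admissible sequence with $\sum_j\e_j^c<\infty$, which covers the rational case.

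In the irrational case take $\e_j=j^{-2/c}$. For $\e\in[\e_{j+1},\e_j]$ and $r=\e_j/\e$,
\[
 \U_\e(t)=r^{-1/\kappa}\U_{\e_j}(rt)+\e^{1/\kappa-1}(m_{\e_j}-m_\e)t.
\]
The last term vanishes if $\kappa\neq1$, and is $O(t\log r)$ if $\kappa=1$. Since $r\to1$, the proof is complete.
\end{proof}

\section{Quenched limits for the hitting times and the position}

Let $K(n)=\max\{k:\tau_k\leq n\}$ and $M(n)=1+\fl{\max_{k\leq n}h(X_k)}$. Then $T_{\fl x}=\inf\{n:M(n)>x\}$. Fix $\eta>0$. By \eqref{diam} and the law of the iterated logarithm, $\P$-a.s.
\begin{equation}\label{space}
 |X_n-K(n)\bar x|+|M(n)-K(n)h(\bar x)|=O\bigl(1+K(n)^{1/2+\eta}\bigr).
\end{equation}
This therefore holds $P_\w$-a.s.\ for almost every $\w$. For an unbounded non-decreasing path $x$ we write $x^{-1}(t)=\inf\{s:x(s)>t\}$.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\w$ for which \eqref{space} and Proposition \ref{Uquenched} hold.

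\textbf{Case I: $\kappa\in(0,1)$.} We have $\U_\e^{-1}(t)=\e K(t\e^{-1/\kappa})+\e$. Inversion is continuous at strictly increasing paths, as a map from the $M_1$-topology to the topology of locally uniform convergence \cite[Corollary 13.6.4]{Whi}. Hence $\U_\e^{-1}\Lra Z^{-1}$, and \eqref{space} gives the limit of $\chi_\e$.

By \eqref{space}, for each $t>0$ the value $\T_\e(t)$ lies between $\U_\e(t-o(1))$ and $\U_\e(t+o(1))$. So the finite dimensional distributions of $\T_\e$ converge to those of $Z$. For non-decreasing paths starting at $0$ this implies convergence in the $M_1$-topology.

\textbf{Case II: $\kappa\in[1,2)$.} We use the following theorem on inversion with centering \cite[Theorem 13.7.1]{Whi}. If $b_\e\to\infty$ and $b_\e(x_\e-\mathrm{id})\to x$ in the $M_1$-topology, with $x(0)=0$, then $b_\e(x_\e^{-1}-\mathrm{id})\to-x$ in the $M_1$-topology.

Take $b_\e=m_\e\e^{1/\kappa-1}$, which tends to infinity, and $x_\e(t)=\e\tau_{\fl{t/\e}}/m_\e$. Then $b_\e(x_\e-\mathrm{id})=\U_\e$ and $x_\e^{-1}(t)=\e K(m_\e t/\e)+\e$. Therefore
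\[
 b_\e\bigl(\e K(m_\e t/\e)-t\bigr)\Lra-Z(t).
\]
For small $\eta$ we have $b_\e\e^{1/2-\eta}\to0$. So \eqref{space} gives $\chi_\e\Lra-Z\bar x$. It also gives $b_\e(y_\e-\mathrm{id})\Lra-Z$, where $y_\e(t)=\e M(m_\e t/\e)/h(\bar x)$. Since $b_\e(y_\e^{-1}-\mathrm{id})=\T_\e$, a second inversion shows that $\T_\e\Lra Z$.
\end{proof}

\begin{rem}\label{same}
For a fixed direction of $\ell$, both $\zeta/\beta$ and the exponent in Theorem \ref{known} are inversely proportional to $\|\ell\|_2$. For a strong bias both are less than $1$, and by Theorem \ref{known}(2) and Case I both are the growth exponent of $X_n\cdot\ell$. Hence they coincide for every bias.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $g>1$ in $\G$. By Theorem \ref{tail}, the integral of $x^{\kappa-1}\hP(\tau>x)$ over $[g^k,g^{k+1}]$ has a positive limit as $k\to\infty$. So $\hE[(\tau\wedge t)^\kappa]\sim A\log t$ for some $A>0$.

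(1) Here $\hE\tau=\infty$. Thus $K(n)/n\to0$ almost surely, and $\mathrm v_P=0$. By Theorem \ref{main}, $\e X_{\fl{m_\e t/\e}}\to t\bar x$ locally uniformly in $t$, in $P_\w$-probability. Every large $n$ can be written as $m_\e t/\e$ with $\e\in\G$ and $1\leq t\leq C$, and then $m_\e\sim A\log n$. The claim follows.

(2) Here $\tau$ is in the domain of attraction of the normal law, with norming constants proportional to $\sqrt{k\log k}$. The inversion in Case II shows that $(K(nt)-nt/\hE\tau)/\sqrt{n\log n}$ converges to a non-degenerate Brownian motion. By Donsker's theorem and \eqref{diam}, $\max_{k\leq nt}|X_k-K(k)\bar x|$ is $O(\sqrt n)$ in probability. It remains to note that $\mathrm v_P=\bar x/\hE\tau$.

(3) The pair $(\e^{1/2}\operatorname{pr}(X_{\tau_{\fl{t/\e}}}),\U_\e(t))$ converges to a L\'evy process $(W,Z)$. Its components are independent, since the first is Gaussian and the second has no Gaussian part. The motion $W$ is non-degenerate because $e_1$ and the points $6e_1+e_i$ are possible regeneration points. Composing with $\U_\e^{-1}$ and using \eqref{diam} completes the proof.
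\end{proof}

\appendix
\section{Proof of Proposition \ref{perc}}\label{app}

Fix $p_c<p''<p'<p$, and write $P_{p'}$ for percolation with parameter $p'$. Let $\mathcal U(x,r)$ be the event that $Q(x,r)$ contains an open path of diameter at least $r$, and that any two open paths of diameter at least $r$ in $Q(x,4r)$ are connected within $Q(x,4r)$. For every supercritical parameter,
\begin{equation}\label{unique}
 \mathcal U(x,r)\text{ has probability at least }1-Ce^{-cr}.
\end{equation}
This is a standard consequence of the Grimmett--Marstrand theorem \cite{GM}; see \cite[Theorem 3.1]{Pis} and \cite[Section 7.4]{Gri}.

\subsection{A repulsion inequality}
Consider percolation in a set $V\subset\Z^d$ with a \emph{target}, which is either infinity or, if $V$ is finite, a subset of $V$. For finite $F\subset V$ let
\[
 \operatorname{cap}(F)=-\log P_{p'}(F\text{ is not connected to the target in }V).
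\]
The next lemma is a sprinkling argument in the spirit of the cluster repulsion estimates in \cite{Pete}.

\begin{lem}\label{repulsion}
There is a $c>0$, depending only on $p$ and $p'$, such that
\[
 E\bigl[e^{c\operatorname{cap}(\C_x)};\ \C_x\text{ misses the target}\bigr]\leq1.
\]
If $\mathcal A$ is a family of animals that miss the target, and $\operatorname{cap}(A)\geq k$ for all $A\in\mathcal A$, then
\[
 P(\C_x,\C_y\in\mathcal A,\ \C_x\neq\C_y)\leq e^{-ck/2}\bigl(P(\C_x\in\mathcal A)+P(\C_y\in\mathcal A)\bigr).
\]
\end{lem}

\begin{proof}
Couple the two parameters monotonically. Let $\mathcal K$ be the set of vertices joined to the target by $p'$-open paths, and let $N_x$ be the number of edges between $\C_x$ and $\mathcal K$. Condition on the $p'$-configuration and on the $p$-states of the edges that do not touch $\mathcal K$. The edges with exactly one endpoint in $\mathcal K$ are then $p$-closed independently, with probability $\rho=(1-p)/(1-p')$. The cluster $\C_x$ misses the target exactly when $x$ lies in a finite $p$-cluster of $V\setminus\mathcal K$ whose edges to $\mathcal K$ are all $p$-closed. Distinct clusters have disjoint sets of such edges. Hence
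\begin{gather*}
 E[\rho^{-N_x};\ \C_x\text{ misses the target}]\leq1,\\
 E[\rho^{-N_y};\ \C_x,\C_y\in\mathcal A,\ \C_x\neq\C_y]\leq P(\C_x\in\mathcal A).
\end{gather*}

For a finite set $F$ that misses the target, let $N(F)$ count the edges from $F$ to vertices joined to the target by $p'$-open paths in $V\setminus F$. By Jensen's inequality,
\[
 e^{-\operatorname{cap}(F)}=E(1-p')^{N(F)}\geq(1-p')^{EN(F)}.
\]
Given $\C_x=A$, the edges not touching $A$ are unconditioned, so $N_x$ has the law of $N(A)$. A second use of Jensen's inequality gives the first claim, with $c=\log\rho/\log(1-p')$.

Similarly, given $\C_x=A$ and $\C_y=A'\neq A$, the sum $N_x+N_y$ has the law of $N(A\cup A')$. So at least one of $\rho^{-N_x}$ and $\rho^{-N_y}$ has conditional mean at least $e^{ck/2}$. This gives the second claim.
\end{proof}

The following lemma is where the assumption $d\geq3$ is essential.

\begin{lem}\label{slab}
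There is a $K_0$ such that, for $V=S[a,a+K_0)$ with target infinity, $\operatorname{cap}(F)\geq c|F|^{1/d}$ for all finite $F\subset V$.
\end{lem}

\begin{proof}
Let $N$ be large and $K_0=10dN$. For $y\in\Z^{d-1}$, let $x_y$ be the vertex of $L_{a+5dN}$ whose last $d-1$ coordinates are $Ny$. Then $Q(x_y,4N)\subset V$. Call $y$ good if $\mathcal U(x_y,N)$ occurs for the parameter $p''$. For neighbors $y,y'$ we have $|x_y-x_{y'}|\leq N+1$. So if $y$ is in an infinite cluster of good sites, then $Q(x_y,N)\conn\infty$ in $V$.

By \eqref{unique} and \cite{LSS}, for large $N$ the good sites dominate a Bernoulli site percolation on $\Z^{d-1}$ of density as close to $1$ as we wish. Since $d-1\geq2$, Peierls' argument shows that this percolation has an infinite cluster, and that the radii of its finite clusters have exponential tails.

The \emph{column} of $y$ is the connected set of vertices of $V$ whose last $d-1$ coordinates are within distance $N$ of $Ny$. The columns cover $V$ and have bounded size. Let $k=\lceil|F|^{1/d}\rceil$. We can choose $\lceil ck\rceil$ sites, at mutual distances greater than $2k+2$, whose columns meet $F$. The events that these sites are connected to distance $k$ in the site percolation are independent, with probabilities bounded below. So, except with probability $Ce^{-ck}$, a fixed fraction of them lie in infinite clusters.

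Raising the parameter from $p''$ to $p'$ opens all edges of each of these columns with probability at least $c$, independently. Hence $F$ fails to be connected to infinity with $P_{p'}$-probability at most $Ce^{-ck}$. Using a single site shows that this probability is also at most $1-c$ when $F\neq\emptyset$. The two bounds together prove the lemma.
\end{proof}

Now let $V$ be $\Z^d$, a half-space, or a slab of thickness at least $K_0$, with target infinity. Disjoint sub-slabs are independent. Averaging over the $K_0$ families of disjoint sub-slabs $S[a,a+K_0)\subset V$, indexed by $a$ modulo $K_0$, gives
\[
 \operatorname{cap}(F)\geq c\,\Xi(F),\qquad\text{where}\quad\Xi(F)=\sum_j|F\cap L_j|^\alpha.
\]
By Lemma \ref{repulsion}, for some $c_0>0$,
\begin{equation}\label{Xi}
 E\bigl[e^{c_0\Xi(\C_x)};\ |\C_x|<\infty\bigr]\leq1.
\end{equation}
Since $\Xi(F)\geq|F|^\alpha$, this proves part (a). Since $\Xi(B)\geq h(B)$ for a bridge, it also gives $\sum_kI(c_0)^k<\infty$, and so $\zeta\geq c_0>0$.

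\subsection{Proof of parts (c) and (d)}
Let $q_n=\sup_{x\in L_0}P(\C_x\text{ is a crossing of }S[0,n))$, and let $A=(\zeta+1)/c_0$. Call a crossing $\Gamma$ \emph{slim} if $\Xi(\Gamma)\leq An$. By \eqref{Xi}, the probability that $\C_x$ is a crossing and is not slim is at most $e^{-(\zeta+1)n}$. A slim crossing has at most $(An)^{1/\alpha}$ vertices. Given a small $\eta>0$, let $M=(A/\eta)^{1/\alpha}$, and call a layer \emph{thin} if it contains at most $M$ vertices of $\Gamma$. For a slim crossing, all but at most $\eta n$ layers are thin.

A slim $\C_x$ therefore contains a crossing $\Gamma'$ of a sub-slab of thickness at least $(1-2\eta)n$, with at most $2M$ vertices in the two extreme layers. The probability that a given such animal is a cluster of that sub-slab is at most $C_Mw(\Gamma')$. Attach two steps in direction $-e_1$ to a lowest vertex of $\Gamma'$, and two steps in direction $e_1$ to a highest vertex. The result is a translate of a bridge $B$ with $h(B)\geq(1-2\eta)n$ and $w(\Gamma')\leq Cw(B)$. The bridge determines $\Gamma'$ up to one of $n^{O(1)}$ translations. By \eqref{bridgeub},
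\[
 q_n\leq e^{-(\zeta+1)n}+C_Mn^{O(1)}e^{-\zeta(1-2\eta)n}.
\]
As $\eta$ is arbitrary, this proves (c). Every crossing has $\Xi\geq n$. So the second claim of Lemma \ref{repulsion} gives, for $n\geq K_0$ and some $c_1>0$,
\begin{equation}\label{double}
 P(\C_x\text{ and }\C_y\text{ are distinct crossings})\leq2e^{-c_1n}q_n.
\end{equation}
Together with (c), this proves (d).

\subsection{Proof of part (e)}
We first exclude frequent double crossings and then create cut points by a local modification. This is the usual scheme of Ornstein--Zernike theory, used for finite clusters with $p$ close to $1$ in \cite{CG}.

\textbf{Step 1: few cells are crossed twice.} Fix $\eta$ small and then an integer $L$ large, and let $\Gamma=\C_x$ be a slim crossing. Let $a_0$ be the first thin layer, and let $a_{i+1}$ be the first thin layer with $a_{i+1}\geq a_i+L$. Let $a_k$ be the last of these in $[0,n)$. The \emph{cells} are the slabs $S[a_i,a_{i+1})$, $0\leq i<k$. The intervals $[a_i,a_i+L)$ cover the thin layers, so for large $n$,
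\[
 a_k-a_0\geq(1-\eta)n-L,\qquad n/(2L)\leq k\leq n/L.
\]
Let $s_i$ be the number of vertices of $\Gamma$ in cell $i$. Then $\sum_is_i^\alpha\leq An$, and so $\prod_is_i\leq(2AL)^{k/\alpha}$. The \emph{gates} are the vertices of $\Gamma$ in the layers $a_0,\dots,a_k$.

We count the possible sequences $(a_i)$ and sets of gates. There are at most $n^{O(1)}(eL)^{n/L}$ sequences. Since $\Gamma$ is connected, its gates can be arranged in a rooted tree in which the parent of a gate in layer $a_i$ lies in one of the layers $a_{i-1},a_i,a_{i+1}$, at distance at most $s_{i-1}+s_i+1$. Here $s_{-1}=s_k=(An)^{1/\alpha}$. Specify the position of the root, the number of gates in each layer, and the parent and displacement of each gate. For given $(a_i)$ and $(s_i)$ this leaves at most $n^{C_M}\prod_{i=0}^{k-1}(2s_i)^{C_M}$ possibilities. To sum over $(s_i)$, increase the exponent by $2$ and use $\sum_{s\geq1}(2s)^{-2}<1$ together with the bound on $\prod s_i$. The total number of possibilities is at most
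\[
 n^{C_M}\exp\bigl(C_Mn\log L/L\bigr),
\]
where $C_M$ does not depend on $L$.

A cell is \emph{double} if $\Gamma$ contains two of its crossings. Each crossing of cell $i$ in $\Gamma$ contains a gate in layer $a_i$. Suppose that at least $n/(100L)$ cells are double. Choosing the double cells, and one or two gates in each cell, costs a further factor of at most $(2M^2)^k$. For fixed choices the cells are independent, and $q_r\leq e^{-(\zeta-\eta)r}$ for $r\geq L$. By \eqref{double}, the probability that $\C_x$ is a slim crossing with this many double cells is at most
\[
 n^{C_M}\exp\Bigl(C_Mn\frac{\log L}L-(\zeta-\eta)\bigl((1-\eta)n-L\bigr)-\frac{c_1n}{100}\Bigr).
\]
For $\eta$ small and $L$ large this is at most $Ce^{-(\zeta+\delta)n}$.

\textbf{Step 2: narrow windows.} Now suppose that $\Gamma$ is slim and has fewer than $n/(100L)$ double cells. At most $n/(100L)$ cells have $s_i>M'=(100AL)^{1/\alpha}$. At least $n/(6L)$ cells lie between heights $2n/5$ and $3n/5$. Among the latter we can therefore find $n/(40L)$ disjoint triples of consecutive cells, none of which is double or has $s_i>M'$.

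The union of such a triple is a slab, and $\Gamma$ contains a crossing $\Gamma'$ of it. A vertex of $\Gamma$ in the middle cell is joined within this slab to an extreme layer. The joining path crosses one of the outer cells, and so it meets $\Gamma'$. Hence the part of $\Gamma$ in the middle cell lies in $\Gamma'$, and has diameter at most $3M'$.

Call the window $W_j=S[10j+1,10j+8)$ \emph{narrow} if $[10j,10j+10)\subset[2n/5,3n/5]$ and $\Gamma\cap W_j$ has diameter at most $3M'$. For $L\geq20$, we have shown that $\Gamma$ has at least $n/(40L)$ narrow windows.

\textbf{Step 3: creating cut points.} Let $\Gamma\ni x$ be a crossing with no cut point of height in $[2n/5,3n/5]$, and let $J$ be a set of indices of its narrow windows. For $j\in J$ choose $y\in\Gamma\cap W_j$ by a fixed rule, and put
\[
 W_j^*=\{z\in W_j:|z_i-y_i|\leq3M'\text{ for }i\geq2\}\supset\Gamma\cap W_j.
\]
Replace the vertices and edges of $\Gamma$ inside $W_j$ by three pieces: the full subgraph on the two lowest layers of $W_j^*$, the full subgraph on its two highest layers, and the segment $(y+\Z e_1)\cap W_j$. Keep all edges with an endpoint outside the windows.

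The resulting animal $\Gamma^J$ is again a possible crossing containing $x$. It has a cut point in $L_{10j+4}$ for each $j\in J$. Every cut point of $\Gamma^J$ with height in $[2n/5,3n/5]$ has height in $[10j,10j+9)$ for some $j\in J$. So $\Gamma^J$ determines $J$ and the sets $W_j^*$, and it arises from at most $C^{|J|}$ animals $\Gamma$. Only edges touching the $W_j^*$ are affected, so $P(\C_x=\Gamma^J)\geq c^{|J|}P(\C_x=\Gamma)$. Summing over $\Gamma$ and $J$ with weights $(c/C)^{|J|}$ gives
\[
 \sum_\Gamma P(\C_x=\Gamma)\,(1+c/C)^{\#\{\text{narrow windows of }\Gamma\}}\leq q_n.
\]
Part (e) follows from this, Steps 1 and 2, and part (c).

\subsection{Proof of part (b)}
For an integer $r\geq8d$ let $\mathcal V(y,r)=\bigcap_{k\geq0}\mathcal U(y+8dke_1,r+k)$. By \eqref{unique} its probability is at least $1-Ce^{-cr}$. On this event, every open path of diameter at least $r$ in $Q(y,4r)$ is joined to infinity within the union of the cubes $Q(y+8dke_1,4(r+k))$. Heights in the $k$th cube are at least $h(y)-4dr+4dk$. Adding up the resistances of the open edges in these cubes, we find that
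\begin{equation}\label{crude}
 R(y)\leq Cr^de^{-\beta(h(y)-4dr)}\qquad\text{on }\mathcal V(y,r)\cap\{y\in\C_\infty\}.
\end{equation}
Next use the event $\mathcal V(y+4dr_0e_1,r_0)$ for the parameter $p'$ and a fixed large $r_0$, together with the FKG inequality. This shows that, with $P_{p'}$-probability at least $c$, any vertex $y$ is joined to infinity within the cone
\[
 \{z:h(z)\geq h(y),\ |z-y|\leq C(1+h(z)-h(y))\}.
\]

Let $r$ be large and suppose that $x\conn\infty$ in $H_a$. If $h(x)\geq a+4dr$, apply \eqref{crude} to $x$. Otherwise let $V=S[a,a+5dr)\cap Q(x,r^3)$, with target $V\cap H_{a+4dr}$. If the cluster of $x$ in $V$ misses the target, it contains vertices at distances $r^2,2r^2,\dots,(r-1)r^2$ from $x$. Their cones, truncated at height $a+4dr+1$, are disjoint subsets of $V$. So this cluster has $\operatorname{cap}\geq cr$, and by Lemma \ref{repulsion} this case has probability at most $e^{-cr}$.

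In the remaining case $x$ is joined within $V$ to a vertex $y$ of the target, by a path of resistance at most $Cr^{3d}e^{-\beta a}$. By a union bound we may assume that $\mathcal V(y,r)$ holds for all $y\in V$. With \eqref{crude} we conclude that
\[
 P\bigl(x\conn\infty\text{ in }H_a,\ R(x)>Cr^{3d}e^{-\beta a}\bigr)\leq Ce^{-cr}.
\]
This proves (b) and completes the proof of Proposition \ref{perc}. \qed

\end{document}
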